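\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\def\kk{\mathbb{K}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\Ac{\mathcal{A}}
\def\Hc{\mathcal{H}}
\def\tr{\operatorname{tr}}

\title{Hitting Sets for Tensor Trains, Hankel Operators and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A tensor train, or set-multilinear algebraic branching program, writes a
multilinear form as a product of matrices of linear forms. We study the
problem of testing whether such a form is zero by evaluating it at points
fixed in advance. For order $d$, $n$ variables per mode and matrices of size
$r$, the known explicit sets of points have size $(nrd)^{O(\log d)}$. We show
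that in characteristic $0$ the exponent can be made independent of the order,
by constructing a set of size $(nr)^{O(1)}2^{O(d\log^2 d)}$. Black-box
identity testing for this model is thus fixed-parameter tractable in $d$, and
polynomial up to almost logarithmic order. The proof follows small subspaces
of the images of the Hankel operators of the tensor. Applications to
non-adaptive reconstruction and to read-once branching programs of small
degree are given.
\end{abstract}

\maketitle

\section{Introduction}

A tensor of high order has too many entries to be stored, and it is usually
handled through a compressed format. One of the most common formats is a
product of matrices. It is called a tensor train in Numerical Analysis
\cite{Os}, a matrix product state in Quantum Physics \cite{PVWC}, and a
set-multilinear algebraic branching program in Arithmetic Complexity
\cite{Ni,FS13}. Often the tensor is unknown and can only be paired with
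tensors of rank $1$. One then wants a short list of such measurements which
detects every non-zero tensor of the format.

In mathematical terms, we consider multilinear forms on $(\kk^n)^d$ of the type
\begin{equation}\label{eq:train}
T(v_1,\ldots,v_d)=U_d(v_d)\cdots U_1(v_1),
\end{equation}
where $U_i$ is a matrix of linear forms with at most $r$ rows and columns.
A \emph{hitting set} is a set of points on which no non-zero form of this type
vanishes identically. Hitting sets of size polynomial in $n,r,d$ exist by a
dimension argument \cite{HS}. Constructing them is a well-known open problem,
regarded as an algebraic analogue of the derandomisation of logarithmic
space \cite{FS13,FSS}.

When the matrices $U_i$ are given, Raz and Shpilka \cite{RS} decide whether
$T=0$ in polynomial time. When only evaluations are allowed, Forbes and Shpilka
\cite{FS13} construct a hitting set of size $(nrd)^{O(\log d)}$.
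Quasi-polynomial bounds for an unknown ordering of the variables are obtained
in \cite{FSS,AGKS}. In characteristic $0$, the size is lowered to about
$nd\,r^{\log d}$ in \cite{GKS}, and \cite{GG} gains further when $r$ is small
compared with $d$. In all these results, the exponent of $r$ for fixed order
$d$ tends to infinity with $d$. To our knowledge, it was open whether it can be
bounded by an absolute constant.

For sums of $r$ tensors of rank $1$, a factor $r^{O(\log d)}$ also appears in
\cite{FS12}. For small orders it has been removed by the recent work
\cite{BLM}, which gives polynomial-size hitting sets for polynomials whose
partial derivatives span a small space. Trains do not have this property:
the form $\prod_{j\le d/2} v_{2j-1}^{t}v_{2j}$ is a train with $r=n$, and its
derivatives span a space of dimension at least $n^{d/2}$. The noncommutative
tests of \cite{OA,BLM} do apply to trains, but they substitute matrices for
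the variables, and so they do not provide measurements of rank $1$.

In this paper we answer the question on the exponent in characteristic $0$.
We construct in deterministic time
\[
(nr)^{O(1)}\,2^{O(d\log^2 d)}
\]
a hitting set of integer points, valid for every ordering of the modes
(Theorem \ref{thm:main}). The implied constants are absolute; they are large,
and we have not tried to optimise them. With $s=nr$, this solves the hitting set
problem for all orders $d=O(\log s/(\log\log s)^2)$. We do not obtain a
polynomial bound for unrestricted order, nor in positive characteristic.

All the modes share one short string of bits, and each mode has a small label
telling it which parts of the string to read. Sharing a source in this way is
an idea of Nisan and Zuckerman \cite{NZ}. The use of advice on how much the
current state knows about the source comes from Raz and Reingold \cite{RR}.
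Their arguments count the states of a Boolean program, whereas the states of
a train fill a vector space. We replace counting by a dichotomy: when the set
of candidates for $v_i$ is made smaller, either the current state survives, or
all its possible successors lie in a small subspace.

Sec.~2 introduces the Hankel operators of a tensor and proves the estimate on
common kernels behind this dichotomy. Sec.~3 gives the algorithm and its proof.
Sec.~4 applies it to reconstruction, to read-once branching programs and to
larger orders.

\section{Hankel operators, tensor trains and common kernels}

\subsection{Notation and preliminaries}

Throughout, $\kk$ is a field of characteristic $0$ and logarithms are in base
$2$. Intervals such as $[a,b]$ and $(a,b]$ consist of integers. The span of a
set $F$ is written $\langle F\rangle$. For a map $A$ between Hermitian spaces,
$A^*$ is its adjoint and $\|A\|^2=\tr(A^*A)$.

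A tensor of order $d$ is a multilinear form on $(\kk^n)^d$. If $\psi$ is a
tensor of positive order and $v\in\kk^n$, we write
$v\star\psi=\psi(v,\cdot,\ldots,\cdot)$ for the contraction of its first mode.
If $P$ is a matrix with $n$ rows and $S$ is a space of such tensors, we set
\[
P\star S=\langle\, v\star\psi : v \text{ a column of } P,\ \psi\in S\,\rangle,
\]
and $P\star\psi=P\star\langle\psi\rangle$. Notice that
$(PG)\star S\subset P\star S$ for every matrix $G$ of suitable size.

\subsection{Tensor trains}

Let $T$ be a tensor of order $d$. For $0\le i\le d$, its $i$-th
\emph{Hankel operator} is the linear map
\[
v_1\otimes\cdots\otimes v_i\ \longmapsto\ T(v_1,\ldots,v_i,\cdot,\ldots,\cdot).
\]
We denote its image by $E_i$. Thus $E_0=\langle T\rangle$, $E_d\subset\kk$, and
contraction by a vector maps $E_{i-1}$ into $E_i$.

\begin{definition}
The \emph{train rank} of $T$ is $\max_i\dim E_i$.
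\end{definition}

\begin{proposition}[\cite{Ni}]\label{prop:nisan}
A tensor has train rank at most $r$ iff it has the form \eqref{eq:train}.
\end{proposition}
\begin{proof}
If \eqref{eq:train} holds, then $T(v_1,\ldots,v_i,\cdot,\ldots,\cdot)$ is a
linear function of the vector $U_i(v_i)\cdots U_1(v_1)$, so that
$\dim E_i\le r$. Conversely, let $T\ne0$. Choose bases of the spaces $E_i$,
with $T$ for $E_0$ and $1$ for $E_d$, and take for $U_i(v)$ the matrix of
contraction by $v$.
\end{proof}

Our problem is therefore the following one.

\par\smallskip\textbf{Hitting set problem.}
{\em Given $n,r,d$, construct a small set $\Hc\subset(\ZZ^n)^d$ such that every
non-zero tensor of order $d$ and train rank at most $r$ is non-zero at some
point of $\Hc$.}
\smallskip

The coefficients of a given tensor generate a subfield of $\kk$ which embeds
in $\CC$. This embedding preserves the ranks of the Hankel operators, as well
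as vanishing at integer points. So it is enough to solve the problem for
$\kk=\CC$, which we assume until the end of Sec.~3.

\subsection{Common kernels}

Let $A_1,\ldots,A_M:X\to Y$ be linear maps between finite-dimensional complex
spaces. For $u\in\CC^M$ and a subspace $S\subset X$, put
\[
A(u)=\sum_a u_aA_a,\qquad \Ac(S)=\sum_a A_a(S).
\]
For a matrix $G$ with $M$ rows, let $Z(G)\subset X$ be the common kernel of the
maps $A(g)$, where $g$ runs over the columns of $G$. We look for matrices $G$
with few columns, described by few bits, for which $\Ac(Z(G))$ is small.

We use the following case of a theorem of King, for the quiver with two
vertices and $M$ parallel arrows. It is a form of operator scaling
\cite{Gu,GGOW}.

\begin{theorem}[{\cite[Prop.~6.5]{Ki}}]\label{thm:king}
Let $x=\dim X$ and $y=\dim Y$ be positive. Assume that $\Ac(X)=Y$ and that
$\dim\Ac(S)>(y/x)\dim S$ for every subspace $0\ne S\subsetneq X$. Then $X$ and
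$Y$ have Hermitian inner products for which
\[
\sum_aA_a^*A_a=\mathrm{Id}_X,\qquad \sum_aA_aA_a^*=\frac xy\,\mathrm{Id}_Y .
\]
\end{theorem}

Bounding a rank by scaling first and then computing a second moment is a method
of \cite{Fo,BDWY}. We apply it to random signs.

\begin{proposition}\label{prop:kernel}
Let $D>0$ and assume that
\begin{equation}\label{eq:expand}
\dim\Ac(S)\ge \dim S/D\quad\text{for every subspace } S\subset X.
\end{equation}
Let $G$ be a random $M\times p$ matrix whose entries are $4$-wise independent
and uniform in $\{\pm1\}$. Then $\EE\dim Z(G)\le (2D/p)\dim X$.
\end{proposition}
\begin{proof}
Suppose first that the hypotheses of Theorem \ref{thm:king} hold, and use the
inner products it provides. Let $g_1,\ldots,g_p$ be the columns of
$G=(g_{aj})$ and let
\[
R=\sum_jA(g_j)^*A(g_j)-p\,\mathrm{Id}_X
 =\sum_j\sum_{a<b}g_{aj}g_{bj}\,(A_a^*A_b+A_b^*A_a).
\]
By $4$-wise independence, the random variables $g_{aj}g_{bj}$ in this sum are
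orthonormal. Hence
\[
\EE\|R\|^2=p\sum_{a<b}\|A_a^*A_b+A_b^*A_a\|^2
\le 2p\sum_{a,b}\|A_a^*A_b\|^2
=2p\,\tr\Big[\Big(\sum_aA_aA_a^*\Big)^2\Big]=\frac{2px^2}{y}.
\]
The operator $R$ acts on $Z(G)$ as $-p$, so $\|R\|^2\ge p^2\dim Z(G)$. As
$x/y\le D$, the bound follows.

For the general case we use induction on $\dim X$, the case $X=0$ being clear.
Let $\mu\ge 1/D$ be the minimum of $\dim\Ac(S)/\dim S$ over non-zero subspaces
$S$, and let $X_1$ attain it with the smallest dimension. The restricted maps
$X_1\to\Ac(X_1)$ satisfy the hypotheses of Theorem \ref{thm:king}. For
$S\supset X_1$ we have
\[
\dim\Ac(S)-\dim\Ac(X_1)\ge\mu\,(\dim S-\dim X_1),
\]
so the induced maps $X/X_1\to Y/\Ac(X_1)$ satisfy \eqref{eq:expand}. Now
$Z(G)\cap X_1$ is the common kernel for the restricted maps, and
$Z(G)/(Z(G)\cap X_1)$ embeds in the common kernel for the induced maps. We
conclude by adding the two bounds.
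\end{proof}

\begin{definition}\label{def:G}
Let $D\ge16$ be a power of $2$. With a word of $252\log D$ bits we associate a
matrix $G$ of size $D^6\times D^3$, called a \emph{condensing matrix of
parameter $D$}. Represent the field with $D^9$ elements by means of the
lexicographically first irreducible polynomial of degree $9\log D$ over
$\mathbb F_2$. Read the word as seven polynomials $f_1,\ldots,f_7$ of degree at
most $3$ over this field. Index the entries of a $D^6\times 2D^2$ array by the
first $2D^8$ field elements. Let $G_j$ be the array whose entry at $\xi$ is
$(-1)^b$, where $b$ is the first bit of $f_j(\xi)$. Then $G$ is
$(G_1|\cdots|G_7)$, completed with zero columns.
\end{definition}

If the word is uniformly random, the seven blocks are independent. By
interpolation, the entries of each block are uniform and $4$-wise independent;
this is the classical construction of \cite{Jo}. In the next statement there is
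no hypothesis on the maps.

\begin{proposition}\label{prop:condense}
Let $M=D^6$ and let $G$ be a random condensing matrix of parameter $D$. For all
linear maps $A_1,\ldots,A_M:X\to Y$,
\[
\EE\dim\Ac(Z(G))\le 2\dim X/D .
\]
\end{proposition}
\begin{proof}
Let $X_0$ be a subspace $S$ maximising $\dim S-D\dim\Ac(S)$. Comparison with
$S=0$ gives $\dim\Ac(X_0)\le\dim X/D$. Comparison with the subspaces
$S\supset X_0$ shows that the induced maps $X/X_0\to Y/\Ac(X_0)$ satisfy
\eqref{eq:expand}. So do their restrictions to any subspace of $X/X_0$.

Let $Z_j\subset X/X_0$ be the common kernel for the induced maps and the matrix
$(G_1|\cdots|G_j)$, with $Z_0=X/X_0$. Condition on $G_1,\ldots,G_{j-1}$ and
apply Proposition \ref{prop:kernel} to $Z_{j-1}$ with $p=2D^2$. This gives
$\EE\dim Z_j\le\EE\dim Z_{j-1}/D$, and so $\EE\dim Z_7\le\dim X/D^7$. The
image of $Z(G)$ in $X/X_0$ lies in $Z_7$. Therefore
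\[
\dim\Ac(Z(G))\le\dim\Ac(X_0)+D^6\dim Z_7,
\]
and the result follows by taking expectations.
\end{proof}

\section{Algorithm}

We start with the construction, and then prove that it yields a hitting set.
Let $n,r\ge1$ and $d\ge2$. Put $m=\lceil\log d\rceil$ and $L=24d$, so that
$d\le 2^m<2d$. Let $q$ be the least power of $2$ such that
\begin{equation}\label{eq:q}
q\ge L^{m+3}\quad\text{and}\quad q^d\ge nr .
\end{equation}
For $0\le k\le m$ put $M_k=q^{12\cdot2^k}$. Put $\ell_0=1$, and
$\ell_k=2^{k-1}$ for $k\ge1$.

A \emph{tape} is a sequence $z=(z_1,\ldots,z_L)$ of words of $1008\log q$ bits;
its positions are called \emph{cells}. An interval $I$ of $\ell_k$ cells
defines a matrix $G_{k,I}$ with $M_k$ rows:
\begin{itemize}
\item If $k\ge1$, it is the condensing matrix of parameter $D=q^{4\ell_k}$
given by the $252\log D$ bits in $I$. Its size is $M_k\times M_{k-1}$.
\item If $k=0$ and $I=\{t\}$, it is the column with entries
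$1,z_t,\ldots,z_t^{M_0-1}$, where $z_t$ is read as an integer.
\end{itemize}

\begin{definition}
A \emph{label} $\omega$ is a sequence $0=a_{m+1}<a_m<\cdots<a_0\le L$ such that
$\ell_k$ divides $a_k-a_{k+1}$ for $0\le k\le m$. We cut $(a_{k+1},a_k]$ into
consecutive intervals of length $\ell_k$, called the \emph{windows of level
$k$}. The last one, $I_k$, is \emph{accepted} and the others are
\emph{rejected}.
\end{definition}

There are at most $L^{m+1}$ labels, and the windows of a label partition
$[1,a_0]$.

\begin{algorithm}[\textsc{Hitting set}]\label{algo}\ \\
\textbf{Input:} integers $n,r\ge1$ and $d\ge2$.\\
\textbf{Output:} a set $\Hc(n,r,d)\subset(\ZZ^n)^d$.
\begin{enumerate}
\item Let $P_m$ be the $n\times M_m$ matrix $(\mathrm{Id}_n\,|\,0)$.
\item For each tape $z$ and each label $\omega$, compute
$P_{k-1}=P_k\,G_{k,I_k}$ for $k=m,\ldots,0$. Let $v(z,\omega)$ be the column
$P_{-1}$.
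\item Return all the points $(v(z,\omega_1),\ldots,v(z,\omega_d))$, where $z$
is a tape and $\omega_1,\ldots,\omega_d$ are labels.
\end{enumerate}
\end{algorithm}

For the analysis, fix a tensor $T\ne0$ of train rank at most $r$. A tape and a
sequence of labels determine the \emph{states}
\[
\psi_0=T,\qquad \psi_i=v(z,\omega_i)\star\psi_{i-1}\in E_i ,
\]
and we want $\psi_d\ne0$. We are going to enclose $\psi_i$ in subspaces
$X_i(t)$ which depend only on the first $t$ cells, with a bound on their
dimension that falls by a factor $q$ at almost every cell. The rejected windows
play no role in the algorithm. In the proof, they are the places where such
subspaces are found.

\begin{definition}\label{def:X}
Fix a tape and labels $\omega_1,\omega_2,\ldots$ For $0\le t\le L$, put
$X_0(t)=E_0$. Assume that $X=X_{i-1}$ is defined, and let $a_k$, $P_k$ and
$v=P_{-1}$ refer to $\omega_i$. Let $I=(t,t+\ell_k]$ be a window of level $k$
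of $\omega_i$.
\begin{itemize}
\item If $k\ge1$, put
\[
Z_I=\{\varphi\in X(t):(P_kG_{k,I})\star\varphi=0\},\qquad Y_I=P_k\star Z_I .
\]
We call $I$ \emph{bad} if $\dim Y_I>q^{-3\ell_k}\dim X(t)$.
\item If $k=0$, we call $I$ \emph{bad} if $\dim X(t)=1$, $P_0\star X(t)\ne0$
and $(P_0G_{0,I})\star X(t)=0$.
\end{itemize}
For $t\le a_1$, let $Y(t)$ be the intersection of $E_i$ with the spaces $Y_I$
of all rejected windows $I\subset[1,t]$. We define
\[
X_i(t)=\begin{cases}
Y(t) & \text{if } 0\le t<a_1,\\
P_0\star X(t) & \text{if } a_1\le t<a_0,\\
v\star X(a_0-1) & \text{if } a_0\le t\le L.
\end{cases}
\]
Finally, $B_i\subset[1,L]$ is the union of the bad windows of
$\omega_1,\ldots,\omega_i$, and
\[
c_i(t)=t-|B_i\cap[1,t]| .
\]
\end{definition}

For fixed labels, $P_k$ depends only on the cells in $[1,a_{k+1}]$. By
induction on $i$, the space $X_i(t)$ depends only on $z_1,\ldots,z_t$. Hence
whether a window is bad depends only on the cells up to its right end.

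There are too many sequences of labels for a union bound to exclude bad windows
altogether. But one tape makes them rare for all sequences at once.

\begin{proposition}\label{prop:tape}
There is a tape such that $|B_i|\le4d$ for all $i\le d$ and all labels
$\omega_1,\ldots,\omega_i$.
\end{proposition}
\begin{proof}
As the sets $B_i$ increase with $i$, it is enough to treat $i=d$. Fix
$\omega_1,\ldots,\omega_d$ and let $z$ be uniformly random. We claim that a
window $I=(t,t+\ell_k]$ of any of these labels satisfies
\begin{equation}\label{eq:bad}
\Pr[\,I\text{ is bad}\mid z_1,\ldots,z_t\,]\le 2q^{-|I|}.
\end{equation}
The conditioning fixes $P_k$ and $X(t)$. If $k\ge1$, we apply Proposition
\ref{prop:condense} to the contractions $X(t)\to E_i$ by the $M_k$ columns of
$P_k$. It gives $\EE\dim Y_I\le2q^{-4\ell_k}\dim X(t)$, and \eqref{eq:bad}
follows from Markov's inequality (if $X(t)=0$, the window is not bad). If
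$k=0$, we may assume that $X(t)=\langle\varphi\rangle$ with
$P_0\star\varphi\ne0$. Then $(P_0G_{0,I})\star\varphi$ is a non-zero
vector-valued polynomial in $z_{t+1}$ of degree less than $q^{12}$. Since
$z_{t+1}$ takes $q^{1008}$ values, \eqref{eq:bad} holds again.

Let $\mathcal I$ be a family of pairwise disjoint windows, possibly of
different labels. Conditioning from left to right, the probability that all of
them are bad is at most $\prod_{I\in\mathcal I}2q^{-|I|}$.

Suppose that $|B_d|>4d$. Take a minimal family of bad windows with union $B_d$
and order it by left ends. By minimality, the windows in odd position are
pairwise disjoint, and so are those in even position. One of these two families
has total length greater than $2d$. The $d$ labels have at most $dL$ windows in
all. Summing over the disjoint families $\mathcal I$ of total length greater
than $2d$, we get
\[
\Pr[\,|B_d|>4d\,]\le q^{-d}\sum_{\mathcal I}\prod_{I\in\mathcal I}2q^{-|I|/2}
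\le q^{-d}\,(1+2q^{-1/2})^{dL}\le 3q^{-d},
\]
because $q^{1/2}\ge L^2\ge2dL$. There are at most $L^{(m+1)d}$ sequences of
labels, and $3L^{(m+1)d}q^{-d}<1$ by \eqref{eq:q}.
\end{proof}

We now choose the labels, one mode after the other. Put $h_i=2^{m+1}+12i$.
Notice that $h_i\le16d$ for $i\le d$.

\begin{proposition}\label{prop:labels}
Let $z$ be as in Proposition \ref{prop:tape}. There are labels
$\omega_1,\ldots,\omega_d$ such that, for $0\le i\le d$ and $0\le t\le L$,
\begin{equation}\label{eq:inv}
0\ne\psi_i\in X_i(t)\qquad\text{and}\qquad
\dim X_i(t)\le q^{\max(0,\;h_i-c_i(t))}.
\end{equation}
\end{proposition}
\begin{proof}
The case $i=0$ is clear. Assume that $\omega_1,\ldots,\omega_{i-1}$ have been
chosen, and write $\psi=\psi_{i-1}$, $X=X_{i-1}$, $h=h_{i-1}$ and $c=c_i$.

\smallskip\emph{The rule.}
We build $\omega_i$ window by window, starting at position $t=0$ and level
$k=m$. At position $t$ and level $k$, we examine $I=(t,t+\ell_k]$. We accept it
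if
\[
(P_kG_{k,I})\star\psi\ne0
\]
and if moreover, in the case $k=0$, we have $\dim X(t)=1$. Otherwise we reject
it. We then move to $t'=t+\ell_k$, and we lower the level by one if $I$ was
accepted. We stop when a window of level $0$ is accepted.

Whether a window is bad does not depend on the later decisions. So $c(t)$ and
$Y(t)$ are determined when position $t$ is reached. We prove that the following
properties hold at each position $t$ reached before stopping, $k$ being the
current level:
\begin{enumerate}
\item[(a)] $P_k\star\psi\ne0$;
\item[(b)] if no window of level $0$ has been examined yet, then
$P_k\star\psi\subset Y(t)$ and $\dim Y(t)\le q^{\,h-c(t)-2^k}$;
\item[(c)] $c(t)\le h$;
\item[(d)] $t\le 20d$.
\end{enumerate}
As $c\le c_{i-1}$, property (c) and \eqref{eq:inv} for $i-1$ imply
\begin{equation}\label{eq:X}
\dim X(t)\le q^{\,h-c(t)}.
\end{equation}

At $t=0$, property (a) holds because $\psi\ne0$ and the columns of $P_m$ span
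$\CC^n$. Property (b) holds because $Y(0)=E_i$ has dimension at most
$r\le q^{2^m}$, while $h\ge2^{m+1}$. Properties (c) and (d) are clear. Assume
now (a)--(d) at $t$, and suppose that we do not stop at $t'$. The rule
preserves (a).

\smallskip\emph{Windows of level $k\ge1$.}
Write $\ell=\ell_k$, so that $2^k=2\ell$ and $c(t')\le c(t)+\ell$. There are
three cases.
\begin{itemize}
\item The window $I$ is accepted. Then $Y(t')=Y(t)$ contains
$P_{k-1}\star\psi$, and its dimension is at most
$q^{\,h-c(t)-2\ell}\le q^{\,h-c(t')-2^{k-1}}$.
\item It is rejected and not bad. Since $\psi\in X(t)$, rejection means that
$\psi\in Z_I$. So $Y(t')=Y(t)\cap Y_I$ contains $P_k\star\psi$. By
\eqref{eq:X},
\[
\dim Y(t')\le q^{-3\ell}\dim X(t)\le q^{\,h-c(t)-3\ell}\le q^{\,h-c(t')-2^k}.
\]
\item It is rejected and bad. Again $P_k\star\psi\subset Y(t')\subset Y(t)$.
As $I\subset B_i$, we have $c(t')=c(t)$, so the bound at $t$ is also the bound
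required at $t'$.
\end{itemize}
This proves (b) at $t'$. By (a) we have $Y(t')\ne0$, so the exponent in (b) is
non-negative. This proves (c).

\smallskip\emph{Windows of level $0$.}
Here $I=\{t+1\}$ is rejected, and (b) is void at $t'$. If $c(t)<h$, then
$c(t')\le h$. If $c(t)=h$, then $X(t)=\langle\psi\rangle$ by \eqref{eq:X}. The
rejection then means that $(P_0G_{0,I})\star\psi=0$. By (a) the window is bad,
and $c(t')=h$. So (c) holds in both cases.

\smallskip\emph{The tape is long enough.}
We have $t'\le21d$. By accepting all further windows, the decisions made so far
extend to a label: this takes at most $\ell_0+\cdots+\ell_m=2^m<2d$ further
cells, and $23d\le L$. Proposition \ref{prop:tape}, applied with this label,
gives $t'-c(t')\le4d$. With (c) we obtain $t'\le h+4d\le20d$, which is (d).
As the position increases at each step, the procedure stops and defines a label
$\omega_i$.

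\smallskip\emph{Conclusion.}
The last window was accepted, so $\psi_i=v\star\psi\ne0$ for
$v=v(z,\omega_i)$. The vector $v$ lies in the column space of every $P_k$,
hence $\psi_i\in P_k\star\psi$ for all $k$. We check \eqref{eq:inv} on the
three ranges of Definition \ref{def:X}.

If $t<a_1$, there is a window $(t_0,t_0+\ell_k]$ of level $k\ge1$ with
$t_0\le t<t_0+\ell_k$, and $X_i(t)=Y(t_0)$. By (b), this space contains
$\psi_i$ and has dimension at most $q^{\,h-c(t_0)-2^k}\le q^{\,h-c(t)}$.

If $a_1\le t<a_0$, then $t$ is one of the positions reached. The space
$X_i(t)=P_0\star X(t)$ contains $\psi_i$. As $P_0$ has $q^{12}$ columns,
\eqref{eq:X} bounds its dimension by $q^{\,12+h-c(t)}=q^{\,h_i-c(t)}$.

If $t\ge a_0$, then $X(a_0-1)=\langle\psi\rangle$ by the rule, and so
$X_i(t)=\langle\psi_i\rangle$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that Algorithm \ref{algo} uses at most
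$(nr)^C\,2^{Cd\log^2d}$ bit operations. Let $\kk$ be a field of characteristic
$0$ and let $T$ be a non-zero multilinear form on $(\kk^n)^d$ which has train
rank at most $r$ for some ordering of its modes. Then $T$ is non-zero at some
point of $\Hc(n,r,d)$.
\end{theorem}
\begin{proof}
There are $q^{1008L}$ tapes and at most $L^{(m+1)d}\le q^d$ sequences of
labels. All the matrices have at most $M_m\le q^{24d}$ rows and columns, and
their entries have $q^{O(1)}$ bits. So the running time is $q^{O(d)}$. By the
minimality of $q$,
\[
q^d\le 2^d\,nr\,L^{(m+3)d}=nr\,2^{O(d\log^2d)},
\]
which gives the first assertion.

The set $\Hc(n,r,d)$ is invariant under permutations of the modes. We may thus
assume that the ordering is the natural one and, by Sec.~2.2, that $\kk=\CC$.
For the tape and the labels of Proposition \ref{prop:labels},
\[
T\big(v(z,\omega_1),\ldots,v(z,\omega_d)\big)=\psi_d\ne0. \qedhere
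\]
\end{proof}

\section{Examples and applications}

A typical train is the joint law $T$ of $d$ successive outputs
$o_1,\ldots,o_d\in[1,n]$ of a hidden Markov chain with $r$ states, whose
transitions may depend on time. Viewing $v_i\in\mathbb R^n$ as a function on
$[1,n]$, we have
\[
T(v_1,\ldots,v_d)=\EE\big[v_1(o_1)\cdots v_d(o_d)\big].
\]
The difference of two such laws has train rank at most $2r$. So the
correlations indexed by $\Hc(n,2r,d)$ determine the law. We first show that a
train can also be computed from measurements of this kind.

\subsection{Non-adaptive reconstruction}

We combine Theorem \ref{thm:main} with the classical recovery of transition
matrices from blocks of a Hankel matrix; see \cite{BBBKV}, and \cite{FS13} for
its use with hitting sets.

\begin{proposition}
One can construct in time $(nr)^{O(1)}2^{O(d\log^2d)}$ a list of integer points
with the following property. From the values on this list of a tensor $T$ of
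train rank at most $r$, a decomposition \eqref{eq:train} is computed with
$(nr)^{O(1)}2^{O(d\log^2d)}$ operations in $\kk$.
\end{proposition}
\begin{proof}
Let $\Hc_{\le i}$ and $\Hc_{>i}$ be the projections of $\Hc(n,r,d)$ on the
first $i$ and the last $d-i$ modes. They are hitting sets for train rank at
most $r$ in orders $i$ and $d-i$. Indeed, a tensor of smaller order can be
multiplied by one non-zero linear form in each missing mode without changing
its train rank. The list is the union of the sets
$\Hc_{\le i-1}\times\{e_1,\ldots,e_n\}\times\Hc_{>i}$ for $1\le i\le d$, where
$(e_a)$ is the standard basis. By linearity, it gives the values of $T$ on
$\Hc_{\le i}\times\Hc_{>i}$. If they all vanish then $T=0$, so assume $T\ne0$.

The elements of $E_i$ have train rank at most $r$, so evaluation on $\Hc_{>i}$
is injective on $E_i$. If $\lambda\ne0$ is a linear form on $E_i$, then
$b\mapsto\lambda(T(b,\cdot))$ is a non-zero tensor of order $i$ and train rank
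at most $r$. So the $T(b,\cdot)$ with $b\in\Hc_{\le i}$ span $E_i$. It follows
that the matrix $(T(b,b'))$, with rows $b'\in\Hc_{>i}$ and columns
$b\in\Hc_{\le i}$, has rank $\dim E_i$.

For $1\le i\le d$, choose an invertible submatrix $\mathbb H_i$ of this size,
with sets of rows $F_i'$ and columns $F_i$. Let $F_0$ consist of the empty
tuple. The $T(b,\cdot)$ with $b\in F_i$ form a basis of $E_i$. In these bases,
the contraction $E_{i-1}\to E_i$ by $v$ has the known matrix
\[
U_i(v)=\mathbb H_i^{-1}\,\big(T(b,v,b')\big)_{b'\in F'_i,\ b\in F_{i-1}} .
\]
Then $T=\mathbb H_d\,U_d(v_d)\cdots U_1(v_1)$, where $\mathbb H_d$ is a scalar.
\end{proof}

\subsection{Read-once branching programs of small degree}

A read-once oblivious algebraic branching program of width $r$, in the order
$x_1,\ldots,x_n$, computes a polynomial $f=W_n(x_n)\cdots W_1(x_1)$. Here $W_l$
is a matrix of univariate polynomials with at most $r$ rows and columns. No
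partition of the variables into modes is given, and $n$ is unrestricted.

\begin{theorem}
In characteristic $0$, the polynomials of total degree at most $d$ computed by
such programs have a hitting set which can be constructed in time
$(nr)^{O(1)}2^{O(d\log^2d)}$.
\end{theorem}
\begin{proof}
Let $f=\sum_\alpha f_\alpha x^\alpha\ne0$ have degree $\delta\le d$. The points
$0,e_1,\ldots,e_n$ deal with $\delta\le1$, so let $\delta\ge2$. For
$a\in[1,n]^\delta$, let $\alpha(a)$ be the exponent vector of
$x_{a_1}\cdots x_{a_\delta}$, and put $w(a)=\sum_j j\,a_j\le nd^2$. The
polarisation of $f$ is the non-zero tensor
\begin{equation}\label{eq:polar}
\begin{aligned}
F(v_1,\ldots,v_\delta)
&=\sum_{J\subset[1,\delta]}(-1)^{\delta-|J|}f\Big(\sum_{j\in J}v_j\Big)\\
&=\sum_a\alpha(a)!\,f_{\alpha(a)}\,v_{1,a_1}\cdots v_{\delta,a_\delta}.
\end{aligned}
\end{equation}
Replace each $v_{j,l}$ by $\tau^{jl}v_{j,l}$, and let $S$ be the leading
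coefficient in $\tau$. It consists of the non-zero terms for which $w(a)$ takes
its largest value $w^*$. Exchanging two entries of $a$ which are in decreasing
order increases $w(a)$ and preserves the coefficient. So only non-decreasing
sequences $a$ occur in $S$.

Consider the matrix of coefficients of $S$, with rows $(a_1,\ldots,a_i)$ and
columns $(a_{i+1},\ldots,a_\delta)$, where $0<i<\delta$. Group the
non-decreasing rows according to the value $l=a_i$, the number of occurrences
of $l$, and the weight $w'=\sum_{j\le i}j\,a_j$. There are at most $n^2d^3$
groups. Inside one group, a column is zero unless
$l\le a_{i+1}\le\cdots\le a_\delta$ and $\sum_{j>i}j\,a_j=w^*-w'$. For the
remaining columns, $\alpha_1,\ldots,\alpha_{l-1}$ depend only on the row, and
$\alpha_l,\ldots,\alpha_n$ depend only on the column. Since
\[
\alpha!\,f_\alpha=W_n^{(\alpha_n)}(0)\cdots W_1^{(\alpha_1)}(0),
\]
each group has rank at most $r$. Hence $S$ has train rank at most $n^2d^3r$.

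By Theorem \ref{thm:main}, $S$ is non-zero at a point of
$\Hc(n,n^2d^3r,\delta)$. After rescaling this point by some
$\tau\in[0,nd^2]$, we get a point where $F$ is non-zero. By \eqref{eq:polar},
$f$ is then non-zero at one of $2^\delta$ partial sums. We take the union of
these sums over all $\delta$, all $\tau$ and all points.
\end{proof}

\subsection{Larger orders}

Beyond the polynomial range, Theorem \ref{thm:main} can replace the first
levels of the recursion of Forbes and Shpilka. We use their result in the
following form \cite{FS13}: read-once oblivious programs of width $r$, in
$p\ge2$ variables of known order and with individual degrees less than $N$,
have an explicit hitting set of size $(pNr)^{O(\log p)}$.

\begin{proposition}
Let $s\ge\max(n,r,d,16)$, $d_0=\max(2,\lfloor\log s/(\log\log s)^2\rfloor)$ and
$p=\lceil d/d_0\rceil$. In characteristic $0$, the tensors of order $d$ and
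train rank at most $r$ have an explicit hitting set of size $s^{O(1+\log p)}$.
In particular, the size is $s^{O(\log\log\log s)}$ for $d=O(\log s)$.
\end{proposition}
\begin{proof}
After multiplying by linear forms in new modes, we may assume that $d=pd_0$.
Cut \eqref{eq:train} into $p$ blocks of $d_0$ consecutive factors. A linear
form in the entries of a block is a tensor of train rank at most $r^2$. So the
values of the block on $\Hc(n,r^2,d_0)$ span the same space as all its values.
This set has $N=s^{O(1)}$ points; let $\Gamma$ be a polynomial curve of degree
less than $N$ through them. As the product is linear in each block,
$T(\Gamma(y_1),\ldots,\Gamma(y_p))$ is non-zero when $T$ is. It is computed by
a read-once oblivious program of width $r$. We conclude by the result just
recalled, or directly if $p=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGKS} M. Agrawal, R. Gurjar, A. Korwar and N. Saxena.
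Hitting-sets for ROABP and sum of set-multilinear circuits.
\emph{SIAM J. Comput.} 44, 2015.

\bibitem{BDWY} B. Barak, Z. Dvir, A. Wigderson and A. Yehudayoff.
Rank bounds for design matrices with applications to combinatorial geometry and
locally correctable codes. \emph{Proc. STOC}, 2011.

\bibitem{BBBKV} A. Beimel, F. Bergadano, N. Bshouty, E. Kushilevitz and
S. Varricchio. Learning functions represented as multiplicity automata.
\emph{J. ACM} 47, 2000.

\bibitem{BLM} S. Bhardwaj, F. Lakhani, P. Mukhopadhyay, R. Saptharishi,
P. Shastri and A. K. Sinhababu. Hitting sets from derivations: Waring rank and
noncommutative ABPs. arXiv:2609.34436, 2026.

\bibitem{FSS} M. A. Forbes, R. Saptharishi and A. Shpilka.
Hitting sets for multilinear read-once algebraic branching programs, in any
order. \emph{Proc. STOC}, 2014.

\bibitem{FS12} M. A. Forbes and A. Shpilka.
On identity testing of tensors, low-rank recovery and compressed sensing.
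\emph{Proc. STOC}, 2012.

\bibitem{FS13} M. A. Forbes and A. Shpilka.
Quasipolynomial-time identity testing of non-commutative and read-once
oblivious algebraic branching programs. \emph{Proc. FOCS}, 2013.
arXiv:1209.2408.

\bibitem{Fo} J. Forster. A linear lower bound on the unbounded error
probabilistic communication complexity. \emph{J. Comput. System Sci.} 65, 2002.

\bibitem{GGOW} A. Garg, L. Gurvits, R. Oliveira and A. Wigderson.
Operator scaling: theory and applications. \emph{Found. Comput. Math.} 20, 2020.

\bibitem{GG} Z. Guo and R. Gurjar. Improved explicit hitting-sets for ROABPs.
\emph{Proc. APPROX/RANDOM}, 2020.

\bibitem{GKS} R. Gurjar, A. Korwar and N. Saxena.
Identity testing for constant-width, and any-order, read-once oblivious
arithmetic branching programs. \emph{Theory Comput.} 13, 2017.

\bibitem{Gu} L. Gurvits. Classical complexity and quantum entanglement.
\emph{J. Comput. System Sci.} 69, 2004.

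\bibitem{HS} J. Heintz and C.-P. Schnorr.
Testing polynomials which are easy to compute. \emph{Proc. STOC}, 1980.

\bibitem{Jo} A. Joffe. On a set of almost deterministic $k$-independent random
variables. \emph{Ann. Probab.} 2, 1974.

\bibitem{Ki} A. D. King. Moduli of representations of finite-dimensional
algebras. \emph{Quart. J. Math. Oxford} 45, 1994.

\bibitem{Ni} N. Nisan. Lower bounds for non-commutative computation.
\emph{Proc. STOC}, 1991.

\bibitem{NZ} N. Nisan and D. Zuckerman. Randomness is linear in space.
\emph{J. Comput. System Sci.} 52, 1996.

\bibitem{OA} OpenAI. One rational matrix hitting point for noncommutative
formulas. Preprint, github.com/openai/math, 2026.

\bibitem{Os} I. V. Oseledets. Tensor-train decomposition.
\emph{SIAM J. Sci. Comput.} 33, 2011.

\bibitem{PVWC} D. P\'erez-Garc\'{\i}a, F. Verstraete, M. M. Wolf and
J. I. Cirac. Matrix product state representations.
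\emph{Quantum Inf. Comput.} 7, 2007.

\bibitem{RR} R. Raz and O. Reingold. On recycling the randomness of states in
space bounded computation. \emph{Proc. STOC}, 1999.

\bibitem{RS} R. Raz and A. Shpilka. Deterministic polynomial identity testing
in non-commutative models. \emph{Comput. Complexity} 14, 2005.

\end{thebibliography}

\end{document}
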